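\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[square]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\pto}{\to_\star}
\newcommand{\tr}[1]{\lVert #1\rVert}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\susp}{\mathsf{susp}}

\begin{document}

\title{The Cohen--Moore--Neisendorfer Exponent Theorem\\ in Homotopy Type Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph*{Abstract:}
In Homotopy Type Theory, the homotopy groups of spheres are known to be finitely presented, but no bound on their torsion which is uniform in the degree has been available. In this paper, we obtain the optimal such bound at every odd prime $p$: the $p$-primary torsion of $\pi_k(S^{2n+1})$ is annihilated by $p^n$ for all $k$. For topological spaces, this is the theorem of Cohen, Moore and Neisendorfer, whose known proofs rest on machinery that is missing from type theory. We give a new, constructive proof which needs neither spectral sequences nor Lie algebras nor James--Hopf invariants. It is an obstruction argument in the universe, in which a bound below a given degree forces the same bound in that degree. We also deduce that the homotopy groups of spheres are finite, with the classical exceptions, and that no sphere of dimension at least $2$ is a $k$-type for any $k$.

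\tableofcontents

\section{Introduction}
\label{sec:intro}

In 1979, \citet{CMN1,CMN2} proved that $p^n$ annihilates the $p$-primary torsion in all homotopy groups of $S^{2n+1}$ when $p\geq 5$ is a prime. The prime $3$ was added by \citet{Nei81}, and the case $n=1$ had been settled by \citet{Selick78}. The theorem improves the bound $p^{2n}$ of \citet{Toda56} and is optimal by a result of \citet{Gray69}. It is one of the few statements that control all homotopy groups of a sphere at once.

Far less is known in Homotopy Type Theory (HoTT). Beyond low-dimensional computations such as $\pi_4(S^3)\cong\bZ/2$ \citep{Brunerie16}, the main general result on these groups is the theorem of Barton and Campion that they are finitely presented, formalised by \citet{BLMM26}. The classical tools are arriving gradually. The Serre spectral sequence was constructed by \citet{vanDoorn18} and made multiplicative by \citet{Kryazhev26}, who points out that the lack of a universal coefficient theorem still blocks its use for homotopy groups. The second James--Hopf map has just been defined by \citet{Cagne26}, and a recent preprint brings in the Adams spectral sequence for the stable groups \citep{ASS26}. To our knowledge, no exponent has been established in HoTT for any sphere of dimension at least $2$, at any prime. Even showing that $S^2$ is not a $k$-type is a long-listed open problem \citep{wiki}.

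The classical proofs are a long way from this state of affairs. The original one decomposes loop spaces by means of differential graded Lie algebras. Later, \citet{GT10} showed how to extend maps over a fibration whose base has attaching maps divisible by $p$, provided that the target has exponent $p$. Their target is a delooping of the fibre $W_n$ of the double suspension $S^{2n-1}\to\Omega^2S^{2n+1}$, and its exponent is derived from the work of Cohen, Moore and Neisendorfer. \citet{Theriault08} turned this method into an independent proof of the exponent theorem. That proof, which is the closest earlier work, uses the delooping of $W_n$, the $p$th James--Hopf invariant and a factorisation of the $p$th power map on $\Omega^2S^{2np+1}$.

In this paper, we prove in HoTT that
\[
 p\cdot\pi_m(W_n)_{(p)}=0 \qquad\text{and}\qquad p^n\cdot\pi_k(S^{2n+1})_{(p)}=0
\]
for every odd prime $p$, all $m,n\geq1$ and all $k>2n+1$. From Cohen, Moore and Neisendorfer we take the fibre of the pinch map of a Moore space and certain iterated commutators in it. From Gray and Theriault we take the idea of playing divisibility by $p$ against an exponent. Two ingredients are new. First, we replace the delooping of $W_n$ by a type of families over $\Omega^2S^{2n+1}$, whose homotopy groups can be read off from univalence. Secondly, we obtain the exponent of $W_n$ by induction on the degree. If it holds below degree $m$, then only one obstruction remains, and this obstruction is divisible by $p^2$. It follows that $p\,\pi_m(W_n)\subseteq p^2\pi_m(W_n)$, which is all we need.

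We proceed in the following order. Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:pinch}, we study the fibre of the pinch map, and in Section~\ref{sec:lifting} we derive a lifting principle from it. Section~\ref{sec:mult} concerns multiplications on localised odd spheres. In Section~\ref{sec:exponent}, we prove the exponent theorem and draw its consequences.

We argue informally in the type theory of the HoTT Book \citep{HoTT13}, without excluded middle, choice or Whitehead's principle. The variables $p$, $n$, $m$ and $k$ range over internal natural numbers. The proofs have not been checked by a proof assistant.

\section{Background}
\label{sec:background}

We fix an odd prime $p$ and a number $n\geq1$, and write
\[
 S:=S^{2n-1},\qquad B:=\Omega S^{2n+1},\qquad G:=\Omega B .
\]
Basepoints are written $\star$, constant loops $1$, and $\sigma:X\pto\Omega\Sigma X$ is the suspension map. Existence means mere existence unless we speak of a construction. Our goals are propositions, so we may make finitely many choices in a proof. An equality between loops, or between maps, that depends on a point of a type is always constructed uniformly in that point.

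\subsection{Connectivity}

Connectivity is indexed as in the HoTT Book. We use the Blakers--Massey theorem \citep{HFLL16}: if the two maps out of $C$ in a pushout square are $a$-connected and $b$-connected, then the map from $C$ to the pullback is $(a+b)$-connected. A special case is Freudenthal's theorem, that $\sigma:S^d\to\Omega S^{d+1}$ is $(2d-2)$-connected.

\begin{lemma}\label{lem:conn}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $u:Z\to Z'$ is $(m-1)$-connected and $T$ is a family of $m$-types over $Z'$, then restriction of sections of $T$ along $u$ is an embedding.
\item The sections of a family of $c$-connected types over $S^d$ form a $(c-d)$-connected type, provided that $c-d\geq-1$.
\item Let $Z$ be simply connected and $\alpha:S^m\pto Z$ with $m\geq2$. The map from $Z$ to the cofibre of $\alpha$ is $(m-1)$-connected, and its kernel on $\pi_m$ is generated by $\alpha$.
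\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is a case of \citep[Lemma 8.6.1]{HoTT13}. Part (ii) follows by induction on $d$: a section over $S^{d+1}$ consists of two points and a section, over $S^d$, of a family of $(c-1)$-connected path types. The map in (iii) is a pushout of the $(m-1)$-connected map $S^m\to\mathbf 1$. As $\alpha$ is $0$-connected, Blakers--Massey shows that the map from $S^m$ to its fibre is $(m-1)$-connected, and hence surjective on $\pi_m$.
\end{proof}

We write $H^i(X;A):=\tr{X\to K(A,i)}_0$, and abbreviate $K_i:=K(\bF_p,i)$ and $H^i(X):=H^i(X;\bF_p)$. For $i<0$, the type $K_i$ is contractible. We use the usual exact sequences for cofibres and pushouts, and at the very end the cup product and the Gysin sequence \citep{Brunerie16,LM24}. A short exact sequence of coefficients gives a fibre sequence of Eilenberg--MacLane spaces, and hence an exact sequence in cohomology. Obstruction classes are provided by the following standard fact.

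\begin{lemma}\label{lem:principal}
Let $Q$ be a family over a pointed, simply connected type $X$. Suppose that $Q(\star)$ is $(i-1)$-connected and $i$-truncated with $i$th homotopy group $A$, where $i\geq2$. Then there is a class $o:H^{i+1}(X;A)$ such that, for every $h:Y\to X$, the family $Q\circ h$ has a section if and only if $h^*o=0$.
\end{lemma}
\begin{proof}
The type $Q(\star)$ is equivalent to $K:=\Omega K(A,i+1)$ \citep{BDR18}. Consider the map $t\mapsto(0=t)$ from $K(A,i+1)$ to the component of $K$ in the universe. On loop spaces, it sends an element of $K$ to translation by that element. Composing with translations gives $(K\simeq K)\simeq K\times(K\simeq_\star K)$, and the second factor is a set. So the map on loop spaces is an embedding, and the fibres of $t\mapsto(0=t)$ are sets. A family of sets over $X$ is constant. Hence there is $o:X\to K(A,i+1)$ with $Q(x)\simeq(0=o(x))$ for all $x$.
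\end{proof}

\subsection{Smash products}

The smash product is symmetric monoidal \citep{Ljungstrom24}. We have $(X\wedge Y\pto Z)\simeq(X\pto(Y\pto Z))$ and $S^1\wedge X\simeq\Sigma X$, and $-\wedge X$ preserves cofibre sequences \citep{vanDoorn18,Graham17}. The swap map of $S^d\wedge S^d\simeq S^{2d}$ has degree $(-1)^d$ \citep[Proposition 4.2.4]{Brunerie16}. The next lemma holds for any homogeneous target. It spares us all coherences in Section~\ref{sec:pinch}.

\begin{lemma}[{\citealp[Section 4]{Ljungstrom24}}; part (i) is due to Cavallo]\label{lem:homog}
Let $C$ be a loop space.
\begin{enumerate}[label=(\roman*)]
\item From a homotopy between the underlying functions of two maps $X\pto C$, one can construct an equality of pointed maps.
\item Two maps $X\wedge Y\pto C$ are equal if their composites with $X\times Y\to X\wedge Y$ are homotopic.
\end{enumerate}
\end{lemma}

If $X$ is the suspension of a pointed type, then $X\pto Z$ is a loop space, and postcomposition with a pointed map preserves its product. By the Eckmann--Hilton argument, this product is the pointwise one when $Z$ is a loop space. Similarly, $\Omega$ takes pointwise products of maps to pointwise products.

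\subsection{Localisation and finite presentability}

We write $\eta:X\to LX$ for localisation at $p$, as developed by \citet{CORS20}. The local types form a reflective subuniverse. In particular, the maps inverted by $L$ are closed under products and pushouts. We need the following results from their paper, in which $X$ is pointed and simply connected.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The type $LX$ is simply connected, $\eta$ identifies $\pi_k(LX)$ with $\pi_k(X)_{(p)}$, and $\Omega\eta:\Omega X\to\Omega LX$ is the localisation of $\Omega X$.
\item\label{L2} If $X$ is truncated and its homotopy groups are $\bZ_{(p)}$-modules, then $X$ is local.
\item\label{L3} Every family of local types over $X$ is the restriction of a family over $LX$.
\end{enumerate}
They state \ref{L3} for the reflection into $L$-separated types, which they show to agree with $L$ on simply connected types.

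Finally, the homotopy groups of spheres are finitely presented \citep{BLMM26}. By Smith normal form, a finitely presented abelian group is a finite sum of copies of $\bZ$ and of cyclic groups of prime power order. Such groups are closed under kernels, cokernels and extensions.

\section{The fibre of the pinch map}
\label{sec:pinch}

Let $\delta:S^{2n-1}\pto S^{2n-1}$ be a map of degree $p$. We use the same letter for its suspensions. Let $M$ be the cofibre of $\delta$, and $q:M\pto S^{2n}$ the map which collapses the bottom sphere. Then $M$ is $(2n-2)$-connected and $\delta\circ q$ is null. The reduced mod $p$ cohomology of $M$ is $\bF_p$ in degrees $2n-1$ and $2n$ and zero otherwise, and $q^*$ is an isomorphism in degree $2n$.

\begin{definition}
Let $F$ be the fibre of $\Sigma q:\Sigma M\to S^{2n+1}$. Its points are pairs $(z,\kappa)$ with $\kappa:\Sigma q(z)=\star$. Fix a pointed null-homotopy $\nu(z):\star=\delta(\Sigma q(z))$. We define an action of $t:B$ on $F$ and pointed maps $\partial:B\to F$, $g:F\to B$ and $f:B\to B$ by
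\[
 (z,\kappa)\cdot t:=(z,\kappa\cdot t),\qquad
 \partial(t):=\star\cdot t,\qquad
 g(z,\kappa):=\nu(z)\cdot\mathsf{ap}_\delta(\kappa),\qquad
 f:=\Omega\delta .
\]
\end{definition}

The type $F$ is simply connected, by the long exact sequence of homotopy groups. We have $g(y\cdot t)=g(y)\cdot f(t)$, and in particular $g\circ\partial=f$. For $v:M$, define
\[
 \alpha_v:F\to F,\qquad \alpha_v(y):=y\cdot\sigma(q(v)).
\]
By naturality of $\sigma$, we have $\sigma(q(v))=\Omega\Sigma q(\sigma(v))$ and $f(\sigma(q(v)))=\sigma(\delta(q(v)))=1$. The maps $\Omega\Sigma q$ and $\partial$ are consecutive in a fibre sequence, so we obtain equalities
\begin{equation}\label{eq:alpha}
 \alpha_v(\star)=\star \qquad\text{and}\qquad g(\alpha_v(y))=g(y).
\end{equation}
We use the first of these to regard $\alpha_v$ as a pointed map.

\subsection{Cohomology}

Consider any family over $S^{2n+1}$, with total type $T$ and fibre $Z$ over the basepoint. Write $z\cdot t$ for the transport of $z:Z$ along $t:B$. For $c:Z\to K_i$, define
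\[
 Dc:Z\to(S^{2n}\pto K_i)\simeq K_{i-2n},\qquad Dc(z)(s):=c(z\cdot\sigma(s))-c(z).
\]
This gives homomorphisms $D:H^i(Z)\to H^{i-2n}(Z)$ which commute with maps of families.

\begin{lemma}[Wang sequence]\label{lem:wang}
There is an exact sequence
\[
 \cdots\to H^i(T)\to H^i(Z)\xrightarrow{D}H^{i-2n}(Z)\to H^{i+1}(T)\to\cdots
\]
in which the first map is restriction.
\end{lemma}
\begin{proof}
By the flattening lemma, $T$ is the pushout of the two maps $S^{2n}\times Z\to Z$ sending $(s,z)$ to $z\cdot\sigma(s)$ and to $z$. Subtracting the value at $\star$ gives $H^i(S^{2n}\times Z)\cong H^i(Z)\times H^{i-2n}(Z)$. The difference map in the Mayer--Vietoris sequence then reads $(c,c')\mapsto(c-c',Dc)$. Its kernel and cokernel are those of $D$.
\end{proof}

\begin{lemma}\label{lem:cohF}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The groups $H^i(B)$ and $H^i(F)$ vanish unless $2n$ divides $i$.
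\item The map $D$ is an isomorphism on $H^i(B)$ for $i>0$, and on $H^i(F)$ for $i\geq2n+2$. The restriction $H^{2n}(\Sigma M)\to H^{2n}(F)$ is an isomorphism.
\item The map $\partial^*:H^i(F)\to H^i(B)$ is zero for $i>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The type $B$ is the fibre of a family with contractible total type, so the claims about $B$ follow from Lemma~\ref{lem:wang}. The type $F$ is the fibre of a family with total type $\Sigma M$. Hence $H^i(F)=0$ for $0<i<2n$, the map $D$ is an isomorphism for $i\geq2n+2$, and there is an exact sequence
\[
 0\to H^{2n}(\Sigma M)\to H^{2n}(F)\xrightarrow{D}H^0(F)\to H^{2n+1}(\Sigma M)\to H^{2n+1}(F)\to H^1(F)=0 .
\]
Let $c:F\to K_{2n}$. The composite $Dc(\star)\circ q$ is the map $v\mapsto c(\alpha_v(\star))-c(\star)$, which is null by \eqref{eq:alpha}. As $q^*$ is injective on $H^{2n}$ and $F$ is connected, the map $D$ in the displayed sequence is zero. The next map is therefore an injection $\bF_p\to\bF_p$, and so $H^{2n+1}(F)=0$. This proves (i) and (ii).

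The map $\partial$ comes from a map of families. For $c:H^{2nk}(F)$ with $k\geq1$, we therefore have $D^k\partial^*c=\partial^*D^kc$, which is zero because $D$ vanishes on $H^{2n}(F)$. By (ii), $\partial^*c=0$.
\end{proof}

\subsection{Iterated commutators}

We now detect each nonzero cohomology group of $F$ on a highly connected type. The maps we use correspond to the iterated Samelson products of \citet{CMN1}; see also \citet{GT10}. Thanks to Lemma~\ref{lem:homog}, we can get their properties directly from \eqref{eq:alpha}, without computing the homology of $\Omega F$. For $i>2n$, we write $\susp:H^{i-2n}(X)\cong H^i(S^{2n}\wedge X)$ for the isomorphism given by the smash adjunction.

\begin{lemma}\label{lem:bracket}
Let $X$ be the suspension of a pointed type and let $\xi:X\pto F$. There is a map $\xi':M\wedge X\pto F$ such that $g\circ\xi'$ is null and, for all $i>2n$ and $c:H^i(F)$,
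\[
 (\xi')^*c=(q\wedge1)^*\,\susp(\xi^*Dc).
\]
\end{lemma}
\begin{proof}
Using the product on $X\pto F$, define a map $M\pto(X\pto F)$ by
\[
 v\mapsto \xi_v:=(\alpha_v\circ\xi)\cdot(\alpha_\star\circ\xi)^{-1}.
\]
It is pointed by cancellation. Let $\xi'$ be its adjoint.

Since $B$ is a loop space, \eqref{eq:alpha} and Lemma~\ref{lem:homog}(i) give equalities of pointed maps $g\circ\alpha_v=g$. Hence $g\circ\xi_v=(g\circ\xi)\cdot(g\circ\xi)^{-1}$ is the constant map. So $g\circ\xi'$ is constant on $M\times X$, and it is null by Lemma~\ref{lem:homog}(ii).

For the formula, represent $c$ by a pointed map. As $K_{i-2n}$ is connected, we may also regard $Dc$ as pointed. Exchanging its arguments gives $\bar c:S^{2n}\pto(F\pto K_i)$. By the definition of $D$, we have $c(\alpha_v(y))=\bar c(q(v))(y)+c(y)$. By Lemma~\ref{lem:homog}(i), this gives an equality of pointed maps $c\circ\alpha_v=\bar c(q(v))+c$. The product on $X\pto K_i$ is pointwise addition and $\bar c(q(\star))=0$, so
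\[
 c\circ\xi_v=\bigl(\bar c(q(v))\circ\xi+c\circ\xi\bigr)-c\circ\xi=\bar c(q(v))\circ\xi .
\]
Thus the two sides of the formula agree on $M\times X$, and Lemma~\ref{lem:homog}(ii) applies again.
\end{proof}

In order to iterate this without losing connectivity, we need a classical splitting of smash products of Moore spaces.

\begin{lemma}\label{lem:split}
If $X\simeq\Sigma^rM$ with $r\geq2$, then $q\wedge1:M\wedge X\to S^{2n}\wedge X$ has a pointed section.
\end{lemma}
\begin{proof}
The type $C:=S^{2n-1}\wedge X$ is an iterated suspension of $M$. For some $j\geq5$ we thus have, up to sign, a cofibre sequence
\[
 S^{j-1}\xrightarrow{\delta}S^{j-1}\xrightarrow{\iota}C\xrightarrow{\kappa}S^j\xrightarrow{\delta}S^j .
\]
We claim that $\pi_j(C)=0$. Since $\delta$ is injective on $\pi_j(S^j)$, the map $\kappa$ is zero on $\pi_j$. Both $\iota$ and $S^{j-1}\to\mathbf 1$ are $(j-2)$-connected, so the map from $S^{j-1}$ to the fibre of $\kappa$ is $(2j-4)$-connected. Hence $\iota$ is surjective on $\pi_j$. By \citet{Brunerie16} and Freudenthal's theorem, $\pi_j(S^{j-1})\cong\bZ/2$ is generated by a suspension $\gamma$. So $\delta\circ\gamma=p\gamma=\gamma$, and $\iota\circ\gamma=\iota\circ\delta\circ\gamma=0$. This proves the claim.

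The map $\delta\wedge1:C\to C$ restricts along $\iota$ to $p\iota=0$. It therefore factors through $\kappa$, and is null by the claim. Its cofibre $M\wedge X$ is thus $C\vee\Sigma C$. The map $q\wedge1$ collapses the summand $C$, and so it has a section.
\end{proof}

\begin{proposition}\label{prop:detect}
For every $k\geq1$, there are a $(2nk-2)$-connected pointed type $X_k$ and a map $\xi_k:X_k\pto F$ such that $\xi_k^*$ is injective on $H^{2nk}(F)$. Moreover, $X_1=S^{2n}$, and $g\circ\xi_k$ is null for $k\geq2$.
\end{proposition}
\begin{proof}
The bottom sphere $S^{2n}\to\Sigma M$ becomes null in $S^{2n+1}$, so it lifts to $\xi_1:S^{2n}\pto F$. This is an isomorphism on $H^{2n}$ by Lemma~\ref{lem:cohF}(ii). Put $X_2:=M\wedge S^{2n}$ and $\xi_2:=\xi_1'$. On $H^{4n}(F)$, the map $\xi_2^*=(q\wedge1)^*\circ\susp\circ\xi_1^*\circ D$ is a composite of isomorphisms.

For $k\geq2$, suppose that $X_k\simeq\Sigma^{2n(k-1)}M$. Put $X_{k+1}:=S^{2n}\wedge X_k$ and $\xi_{k+1}:=\xi_k'\circ\Delta$, where $\Delta$ is the section from Lemma~\ref{lem:split}. On $H^{2n(k+1)}(F)$, the map $\xi_{k+1}^*=\susp\circ\xi_k^*\circ D$ is injective. The composites with $g$ are null by Lemma~\ref{lem:bracket}.
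\end{proof}

\section{The lifting principle}
\label{sec:lifting}

The factorisation $f=g\circ\partial$ makes obstructions divisible by $p$ twice: once by Proposition~\ref{prop:detect} and once by Lemma~\ref{lem:cohF}(iii). We can use the first factor at every stage of a Postnikov tower. The second is used at a single stage, when we pass from $F$ to $B$.

\begin{proposition}\label{prop:lift}
Let $\Lambda$ be a family over $B$ such that $\Lambda(1)$ is simply connected and truncated. Suppose that the groups $A_i:=\pi_i(\Lambda(1))$ are finite and annihilated by $p^2$, and that for some $k\geq1$
\begin{enumerate}[label=(\alph*)]
\item the family $\Lambda\circ\sigma$ over $S^{2n}$ has a section,
\item $pA_{2nj-1}=0$ for $1\leq j<k$,
\item $A_{2nj-1}=0$ for $j>k$.
\end{enumerate}
Then $\Lambda\circ f$ has a section.
\end{proposition}
\begin{proof}
By an \emph{$i$-section} over $F$ we mean a section of $y\mapsto\tr{\Lambda(g(y))}_i$, and by an $i$-section over $B$ a section of $t\mapsto\tr{\Lambda(f(t))}_i$. Since $g\circ\partial=f$, the former restrict along $\partial$ to the latter. For $i\leq1$, these families are contractible.

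Let $i\geq2$ and let $s$ be an $(i-1)$-section over $F$ or $B$. The fibres of $\tr{\Lambda}_i\to\tr{\Lambda}_{i-1}$ over $s$ form a family as in Lemma~\ref{lem:principal}. We get a class $o(s)$ of degree $i+1$ with coefficients in $A_i$. Its restriction along a map vanishes exactly when the restriction of $s$ lifts to the $i$-truncation.

Both $pA_i$ and $A_i/p$ are finite sums of copies of $\bF_p$. So Lemma~\ref{lem:cohF}(i) and (iii) and Proposition~\ref{prop:detect} also hold with these coefficients. By Lemma~\ref{lem:cohF}(i) and the coefficient sequence, $o(s)=0$ unless $i=2nj-1$ for some $j$.

Suppose then that $i=2nj-1$ and that $s$ is an $(i-1)$-section over $F$. We claim that
\begin{equation}\label{eq:div}
 o(s)\text{ lies in the image of }H^{2nj}(F;pA_i)\to H^{2nj}(F;A_i).
\end{equation}
The family $\Lambda\circ g\circ\xi_j$ has a section. For $j\geq2$, this is because $g\circ\xi_j$ is null. For $j=1$, it follows from (a), since $g\circ\xi_1$ factors through $\sigma$ by Freudenthal's theorem. The inclusion of the basepoint in $X_j$ is $(i-2)$-connected. By Lemma~\ref{lem:conn}(i), the sections of $\tr{\Lambda\circ g\circ\xi_j}_{i-1}$ therefore embed in the connected type $\tr{\Lambda(1)}_{i-1}$, and any two of them are merely equal. Hence $s\circ\xi_j$ is the truncation of a section of $\Lambda\circ g\circ\xi_j$, which gives $\xi_j^*o(s)=0$. By Proposition~\ref{prop:detect}, the image of $o(s)$ in $H^{2nj}(F;A_i/p)$ vanishes. This proves \eqref{eq:div}.

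By \eqref{eq:div} and (b), all obstructions over $F$ with $i<2nk-1$ vanish, so there is a $(2nk-2)$-section $s$ over $F$. We claim that $s\circ\partial$ lifts to a $(2nk-1)$-section over $B$. This is trivial if $2nk-1=1$. Otherwise, $\partial^*o(s)=0$ by \eqref{eq:div} and Lemma~\ref{lem:cohF}(iii). By (c), all later obstructions over $B$ vanish. As $\Lambda$ is truncated, we reach a section of $\Lambda\circ f$ after finitely many steps.
\end{proof}

\section{Multiplying on odd spheres}
\label{sec:mult}

We now introduce the family to which the lifting principle will be applied, and prepare the ground for hypothesis~(a).

\begin{definition}
The double suspension is the map $e:=\Omega\sigma\circ\sigma:S\pto G$. For $x:G$, we put $W(x):=\sum_{a:S}(e(a)=x)$. We write $W_n$ for the pointed type $W(1)$.
\end{definition}

The type $G$ is connected, so a proposition about $W(x)$ holds for all $x$ once it holds for $x=1$. By the long exact sequence of $e$, the groups $\pi_m(W_n)$ with $m\geq2$ are finitely presented.

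\begin{lemma}\label{lem:LW}
We have $\pi_1(W_1)\cong\bZ/2$, and $W_n$ is $(4n-4)$-connected for $n\geq2$. For all $n$, the type $LW_n$ is $(2n-1)$-connected and $\eta$ identifies $\pi_m(LW_n)$ with $\pi_m(W_n)_{(p)}$.
\end{lemma}
\begin{proof}
By Freudenthal's theorem, $e$ is the composite of a $(4n-4)$-connected and a $(4n-3)$-connected map. For $n\geq2$ we have $4n-4\geq2n-1$, and \ref{L1} gives the rest.

For $n=1$, the map $e$ is an isomorphism on $\pi_1$, so the composite $S^1\to G\to\tr{G}_1$ is an equivalence. Hence $W_1\simeq\Omega G'$, where $G'$ is the simply connected fibre of $G\to\tr{G}_1$. Thus $\pi_1(W_1)\cong\pi_4(S^3)\cong\bZ/2$. By \ref{L1}, $LW_1\simeq\Omega LG'$ has the stated homotopy groups, and it is simply connected because $p$ is odd.
\end{proof}

\begin{lemma}\label{lem:mult}
The family $(a,b)\mapsto LW(e(a)\cdot e(b))$ over $S\times S$ has a section.
\end{lemma}
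\begin{proof}
By Lemma~\ref{lem:conn}(ii), applied twice, every family of $(4n-3)$-connected types over $S\times S$ has a section. This settles the case $n=1$. For $n\geq2$, we apply it to the fibres of $LW\to\tr{LW}_{4n-3}$, and see that it suffices to find a section of $\tr{LW(e(a)\cdot e(b))}_{4n-3}$.

In this case $G$ is simply connected. Lemmas~\ref{lem:principal} and~\ref{lem:LW} give an obstruction class in $H^{4n-2}(G;A)$ for the family $\tr{LW}_{4n-3}$, where $A$ is a $\bZ_{(p)}$-module. Let $\theta:H^{4n-2}(S\times S;A)$ be its pullback along $(a,b)\mapsto e(a)\cdot e(b)$. The product on $G$ is commutative, so $\theta$ is fixed by the swap map. On the other hand, $H^{4n-2}(S\vee S;A)=0$, so $\theta$ comes from $S\wedge S$, where the swap map has degree $-1$. Hence $\theta=-\theta$. As $2$ is invertible on $A$, we get $\theta=0$.
\end{proof}

A first consequence is a type-theoretic form of a theorem of \citet{Adams61}.

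\begin{corollary}\label{cor:hspace}
The localisation of every odd-dimensional sphere is an H-space.
\end{corollary}
\begin{proof}
Let $\rho_x:LW(x)\to LS$ extend $\eta\circ\pr_1:W(x)\to LS$. Composing $\rho$ with the section from Lemma~\ref{lem:mult} gives $\mu:S\times S\to LS$. Setting $a$ or $b$ to $\star$ in that section gives a section of $LW\circ e$ over $S$. By Lemmas~\ref{lem:conn}(ii) and~\ref{lem:LW}, such sections form a connected type, and one of them is $a\mapsto\eta(a,\mathsf{refl})$. Hence $\mu(-,\star)=\eta=\mu(\star,-)$. Since $L$ inverts $\eta\times\eta$, the map $\mu$ extends to $LS\times LS$. The unit laws hold by uniqueness of extensions along $\eta$.
\end{proof}

This lets us trade $f$ for the $p$th power map of $B$.

\begin{corollary}\label{cor:power}
If $\Lambda$ is a family of local types over $B$, then $\Lambda\circ f$ is merely equal to $t\mapsto\Lambda(t^p)$.
\end{corollary}
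\begin{proof}
Let $\mu$ be a multiplication on $LS^{2n+1}$. This type is simply connected, so we may assume that the unit laws are equalities of pointed maps. Define $h_r:S^{2n+1}\pto LS^{2n+1}$ by $h_1:=\eta$ and $h_{r+1}(z):=\mu(h_r(z),\eta(z))$. Then $\Omega h_p(t)=\Omega\eta(t)^p=\Omega\eta(t^p)$. In particular, $h_p$ represents $p$ times the class of $\eta$ in $\pi_{2n+1}(LS^{2n+1})$, so $h_p=\eta\circ\delta$. Hence $\Omega\eta(f(t))=\Omega\eta(t^p)$. By \ref{L1} and \ref{L3}, the family $\Lambda$ factors through $\Omega\eta$.
\end{proof}

\section{The exponent theorem}
\label{sec:exponent}

Fix $m\geq2$. We first replace $W$ by an approximation which sees $\pi_m(W_n)$ only modulo $p^2$. Let us call a type \emph{good} if it is local and $m$-truncated and if, at every basepoint, its $m$th homotopy group is annihilated by $p^2$.

\begin{lemma}\label{lem:V}
There are a family $V$ of good types over $G$ and a fibrewise map $u_x:W(x)\to V(x)$ such that
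\begin{enumerate}[label=(\roman*)]
\item for every good type $T$, precomposition with $u_x$ is an equivalence $(V(x)\to T)\simeq(W(x)\to T)$,
\item $u_1$ identifies $\pi_i(V(1))$ with $\pi_i(W_n)_{(p)}$ for $i<m$, and $\pi_m(V(1))$ with $\pi_m(W_n)/p^2$,
\item each $V(x)$ is $(2n-1)$-connected.
\end{enumerate}
\end{lemma}
\begin{proof}
By univalence, a good type $V(x)$ with a map $u_x$ satisfying (i) is unique, in the sense that such pairs form a proposition. It therefore suffices to treat $x=1$.

Choose generators $a_1,\dots,a_r$ of $A:=\pi_m(W_n)$. Let $Z$ be obtained from $LW_n$ by attaching an $(m+1)$-cell along each $p^2\eta_*(a_l)$, and put $V(1):=\tr{LZ}_m$. Parts (ii) and (iii) follow from Lemmas~\ref{lem:conn}(iii) and~\ref{lem:LW}, from \ref{L1}, and from $A_{(p)}/p^2\cong A/p^2$. By \ref{L2}, $V(1)$ is good.

Let $T$ be good. By (ii), the map $LW_n\to V(1)$ is $(m-1)$-connected, so $(V(1)\to T)\to(LW_n\to T)$ is an embedding. It is also surjective. Indeed, a map $LW_n\to T$ kills the finitely many attaching maps, so it extends to $Z$, and then to $\tr{LZ}_m$. Finally, $(LW_n\to T)\simeq(W_n\to T)$ since $T$ is local.
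\end{proof}

For every map $h:G\to G$, part (i) and path induction give equivalences
\begin{equation}\label{eq:maps}
 \prod_{x:G}\bigl(V(x)\to V(h(x))\bigr)\;\simeq\;\prod_{x:G}\bigl(W(x)\to V(h(x))\bigr)\;\simeq\;\prod_{a:S}V(h(e(a))).
\end{equation}
By part (iii) and Lemma~\ref{lem:conn}(ii), \emph{these three types are connected}. Taking $h$ to be the identity, we see that every fibrewise self-map of $V$ is merely equal to the identity, and so is an equivalence.

\begin{lemma}\label{lem:tau}
There is a family of equivalences $\tau_{b,x}:V(x)\simeq V(x\cdot e(b))$, indexed by $b:S$ and $x:G$.
\end{lemma}
\begin{proof}
Each $u_x$ factors uniquely through $LW(x)$, so Lemma~\ref{lem:mult} gives a section of $(a,b)\mapsto V(e(a)\cdot e(b))$. By \eqref{eq:maps} with $h(x)=x\cdot e(b)$, this is a family of maps $\tau_{b,x}$. As $S$ is connected, it suffices to check that they are equivalences for $b=\star$. In that case, the equality $x\cdot e(\star)=x$ turns them into a fibrewise self-map of $V$.
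\end{proof}

The next two propositions make up the induction step.

\begin{proposition}\label{prop:section}
Suppose that $p\cdot\pi_i(W_n)_{(p)}=0$ for $1\leq i<m$. Then the family $y\mapsto V(y^p)$ over $G$ has a section.
\end{proposition}
\begin{proof}
Let $\mathcal U$ be the universe. For $t:B$, let $\Lambda(t)$ be the type of those families $T:(1=t)\to\mathcal U$ for which the pair $(t,T)$ is merely equal to $(1,V)$. Transport in $\Lambda$ along $y:G$ sends $T$ to $x\mapsto T(x\cdot y^{-1})$. As $G$ is connected, $\Lambda(1)$ is the component of $V$ in $G\to\mathcal U$.

By univalence, \eqref{eq:maps} and the equivalences $\tau_{a,1}:V(1)\simeq V(e(a))$, we have
\[
 \Omega\Lambda(1)\;\simeq\;\prod_{x:G}\bigl(V(x)\to V(x)\bigr)\;\simeq\;\prod_{a:S}V(e(a))\;\simeq\;(S\to V(1)).
\]
This type is small, connected and $m$-truncated. So $\Lambda(1)$ is simply connected and truncated, and we may regard $\Lambda$ as a family of small types \citep{Rijke17}. Evaluation at $\star$ is a map $(S\to V(1))\to V(1)$ with fibre $\Omega^{2n-1}V(1)$, and the constant maps give a section of it. Hence, for $i\geq2$,
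\[
 A_i:=\pi_i(\Lambda(1))\;\cong\;\pi_{i-1}(V(1))\oplus\pi_{i+2n-2}(V(1)).
\]
By our assumption and Lemma~\ref{lem:V}(ii), the groups $\pi_l(V(1))$ are finite. They are annihilated by $p$ for $l<m$ and by $p^2$ for $l=m$, and they vanish for $l>m$. So each $A_i$ is finite and annihilated by $p^2$.

Let us check the remaining hypotheses of Proposition~\ref{prop:lift}, with $k\geq1$ the least number such that $2n(k+1)-3\geq m$.
\begin{enumerate}[label=(\alph*)]
\item To give a section of $\Lambda\circ\sigma$ over $S^{2n}=\Sigma S$, it suffices to identify $V$ with its transport along $\Omega\sigma(\sigma(b))=e(b)$, for each $b:S$. This is Lemma~\ref{lem:tau} and univalence.
\item The group $A_{2nj-1}$ involves the degrees $l=2nj-2$ and $l=2n(j+1)-3$. For $j<k$, both are less than $m$.
\item For $j>k$, both degrees are at least $2n(k+1)-2>m$.
\end{enumerate}
Thus $\Lambda\circ f$ has a section. The fibres of $\Lambda$ are local by \ref{L2}, so Corollary~\ref{cor:power} gives a section $s$ of $t\mapsto\Lambda(t^p)$. As $\Lambda(1)$ is connected, we may choose an identification of $s(1)$ with $V$.

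The map $t\mapsto t^p$ acts on loops by $y\mapsto y^p$. Applying $s$ to $y:G$ therefore identifies $V$ with its transport along $y^p$. That is, we construct $V(x\cdot(y^p)^{-1})\simeq V(x)$ for all $x$ and $y$. Taking $x=y^p$ gives $V(1)\simeq V(y^p)$, and the image of $u_1(\star)$ is the required section.
\end{proof}

\begin{proposition}\label{prop:additive}
If $y\mapsto V(y^p)$ has a section, then $p\,\pi_m(W_n)\subseteq p^2\pi_m(W_n)$.
\end{proposition}
\begin{proof}
As $V(1)$ is simply connected, unpointed maps into it induce well-defined homomorphisms on $\pi_m$. So a fibrewise map $\varphi:\prod_x(W(x)\to V(x^r))$ induces, at $x=1$, a homomorphism $\varphi_*:\pi_m(W_n)\to\pi_m(V(1))$. Since the types in \eqref{eq:maps} are connected, this homomorphism depends only on $r\geq1$. We claim that it is $r\,u_*$.

For $r=1$, take $\varphi=u$. For the step, define by path induction
\[
 \mu_{x,y}:V(x)\times W(y)\to V(x\cdot y),\qquad \mu_{x,e(b)}(v,(b,\mathsf{refl})):=\tau_{b,x}(v).
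\]
On $\pi_m$, the map $\mu_{1,1}$ induces $(\beta,\gamma)\mapsto\lambda(\beta)+\lambda'(\gamma)$, where $\lambda$ and $\lambda'$ come from its restrictions to the two factors. Through the unit laws of $G$, both
\[
 w\mapsto\mu_{x,1}(u_x(w),\star)\qquad\text{and}\qquad w\mapsto\mu_{1,x}(u_1(\star),w)
\]
are fibrewise maps $W(x)\to V(x)$. By the case $r=1$, we get $\lambda\circ u_*=u_*$ and $\lambda'=u_*$. Given $\varphi$ with $\varphi_*=r\,u_*$, the fibrewise map $w\mapsto\mu_{x^r,x}(\varphi_x(w),w)$ takes values in $V(x^{r+1})$ and induces $\lambda\circ(r\,u_*)+\lambda'=(r+1)u_*$. This proves the claim.

A section $s$ of $y\mapsto V(y^p)$ gives the fibrewise map $\varphi_x(w):=s(x)$, which is constant on each fibre. Hence $p\,u_*=0$. By Lemma~\ref{lem:V}(ii), the kernel of $u_*$ is $p^2\pi_m(W_n)$.
\end{proof}

We can now let $m$ vary and run the induction.

\begin{theorem}\label{thm:W}
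For every odd prime $p$ and all $m,n\geq1$, the group $\pi_m(W_n)$ is finite and its $p$-primary part is annihilated by $p$.
\end{theorem}
\begin{proof}
The case $m=1$ is Lemma~\ref{lem:LW}. Let $m\geq2$ and assume the statement in lower degrees. By Propositions~\ref{prop:section} and~\ref{prop:additive}, the finitely presented group $A=\pi_m(W_n)$ satisfies $pA\subseteq p^2A$. So its decomposition into cyclic groups contains neither $\bZ$ nor any $\bZ/p^r$ with $r\geq2$.
\end{proof}

\begin{theorem}\label{thm:main}
For every odd prime $p$, every $n\geq0$ and every $k>2n+1$, the group $\pi_k(S^{2n+1})$ is finite and its $p$-primary part is annihilated by $p^n$.
\end{theorem}
\begin{proof}
For $n=0$, the group is trivial. For $n\geq1$, the long exact sequence of $e$ contains
\[
 \pi_{k-2}(S^{2n-1})\to\pi_k(S^{2n+1})\to\pi_{k-3}(W_n).
\]
The statement follows by induction on $n$ and Theorem~\ref{thm:W}.
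\end{proof}

The bound cannot be lowered. Classically, the homotopy groups of $S^{2n+1}$ contain elements of order $p^n$ \citep{Gray69}, so a smaller bound would fail in the model of HoTT in spaces.

\subsection{Back to Serre's theorems}

We finish with the even spheres and with the existence of torsion. The splitting, the finiteness statement and the existence of $p$-torsion below are classically due to \citet{Serre51,Serre53}.

\begin{theorem}\label{thm:even}
For every odd prime $p$, every $n\geq1$ and every $k\geq2$, we have
\[
 \pi_k(S^{2n})_{(p)}\cong\pi_{k-1}(S^{2n-1})_{(p)}\oplus\pi_k(S^{4n-1})_{(p)}.
\]
The $p$-primary torsion of $\pi_k(S^{2n})$ is annihilated by $p^{2n-1}$, and the group is finite unless $k=2n$ or $k=4n-1$.
\end{theorem}
\begin{proof}
For $n=1$, the isomorphism comes from the Hopf fibration. For $n\geq2$, apply the Hopf construction \citep[Section 8.5.2]{HoTT13} to the connected H-space $LS$ of Corollary~\ref{cor:hspace}. We get a fibre sequence $LS\to LS*LS\to\Sigma LS$, in which transport along the meridian of $a$ is multiplication by $a$. By the unit laws, $\sigma$ is a section of the connecting map $\Omega\Sigma LS\to LS$. Hence
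\[
 \pi_k(\Sigma LS)\cong\pi_{k-1}(LS)\oplus\pi_k(LS*LS).
\]
The maps $S^{2n}\to\Sigma LS$ and $S^{4n-1}\simeq S*S\to LS*LS$ are built from $\eta$ by products and pushouts, so they are inverted by $L$. All these types are simply connected, and \ref{L1} gives the isomorphism. The other claims follow from Theorem~\ref{thm:main} and finite presentability.
\end{proof}

\begin{theorem}\label{thm:nontrunc}
For every odd prime $p$ and every $n\geq1$, some group $\pi_k(S^{2n+1})$ with $2n+1<k\leq2np$ contains an element of order $p$. No sphere of dimension at least $2$ is a $k$-type for any $k$.
\end{theorem}
\begin{proof}
The groups in question are finite by Theorem~\ref{thm:main}, so the first claim is decidable. Suppose that it fails, and let $K:=\tr{B}_{2n}\simeq K(\bZ,2n)$. By \ref{L1}, the map $LB\to LK$ is $(2np-1)$-connected. As $K_{2np}$ is local, Lemma~\ref{lem:conn}(i) shows that $H^{2np}(K)\to H^{2np}(B)$ is injective. Let $\iota:H^{2n}(K)$ be the mod $p$ reduction of the fundamental class, and let $c$ be its image in $H^{2n}(B)$. We reach a contradiction by showing that the cup powers satisfy $\iota^p\neq0$ and $c^p=0$.

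By the Gysin sequence of $S^1\to\mathbf 1\to K(\bZ,2)$, all powers of the mod $p$ fundamental class $z$ of $K(\bZ,2)$ are nonzero. The $n$th power of the integral fundamental class is a map $K(\bZ,2)\to K$ which pulls $\iota^p$ back to $z^{np}$. So $\iota^p\neq0$.

Let $a:S^{2n}\times B\to B$ send $(s,t)$ to $t\cdot\sigma(s)$. As $B$ is connected, $Dc$ is constant, so $a^*c=\pr_2^*c+\pr_1^*\gamma$ for some $\gamma:H^{2n}(S^{2n})$. These classes commute and $\gamma^p=0$. In characteristic $p$, it follows that $a^*(c^p)=\pr_2^*(c^p)$. Hence $D(c^p)=0$, and $c^p=0$ by Lemma~\ref{lem:cohF}(ii).

By the first claim and Theorem~\ref{thm:even}, the homotopy groups of a sphere of dimension at least $2$ contain $p$-torsion for every odd prime $p$. Finitely many finitely presented groups have torsion at only finitely many primes, so such a sphere cannot be truncated.
\end{proof}

\section{Conclusions and future work}

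We have proved in HoTT that the fibre of the double suspension has homotopy exponent $p$ at every odd prime (Theorem~\ref{thm:W}), and deduced the optimal bound $p^n$ for $S^{2n+1}$ (Theorem~\ref{thm:main}). Together with Theorems~\ref{thm:even} and~\ref{thm:nontrunc}, this shows that every sphere of dimension at least $2$ has nonzero $p$-primary torsion of bounded order at every odd prime. In particular, the exponent of $S^3$ at $p$ is exactly $p$.

Three questions remain. First, our results concern homotopy groups. Classically, the $p$th power map of the localisation of $G$ factors through the double suspension. Proposition~\ref{prop:section} gives an approximation to such a factorisation for each $m$, but assembling these would call for choice and Whitehead's principle, and we do not know whether they can be avoided. Secondly, we have not constructed elements of order $p^n$ inside HoTT for $n\geq2$. Finally, the prime $2$ is not covered, since Lemmas~\ref{lem:split},~\ref{lem:LW} and~\ref{lem:mult} use that $p$ is odd. The natural first goal there is the bound $4^n$ of \citet{James57}.

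\end{document}
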